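\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hd}{\mathbb{H}^d}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\stab}{\mathrm{stab}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bs}{\backslash}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title{Systolic lattice extensions of geometrically finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

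\begin{abstract}
Let $q$ be an admissible quadratic form of signature $(d,1)$ over a totally real number field $k$. Huang and Zevenbergen proved that every classical Schottky subgroup of $\SO'(q,k)$ extends to a lattice with no new short geodesics. We prove the same for every torsion-free geometrically finite subgroup of $\PO(q,k)$ whose parabolic elements have unipotent powers. This last condition is necessary. As applications, every convex cocompact free group is a geometric limit of cocompact lattices, and every finite volume hyperbolic manifold with holonomy in $\mathrm{O}'(q,k)$ embeds as a totally geodesic hypersurface of a finite volume hyperbolic manifold.
\end{abstract}

\maketitle

\section{Introduction}

Which discrete groups of isometries of $\Hd$ are subgroups of lattices? In dimension $3$, Brooks \cite{Brooks} showed that a geometrically finite group acquires this property after an arbitrarily small deformation. In all dimensions, Huang and Zevenbergen \cite{HZ} recently constructed lattice extensions which also control the bottom of the length spectrum. Their definition is as follows, where $\ell$ denotes translation length.

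\begin{definition*}
Let $D>0$. A lattice $\Gamma\leq\Isom(\Hd)$ containing $F$ is a \textbf{$D$-systolic lattice extension of $F$} if each loxodromic $\gamma\in\Gamma$ with $\ell(\gamma)\leq D$ has a $\Gamma$-conjugate in $F$.
\end{definition*}

The main theorem of \cite{HZ} provides such extensions for the classical Schottky subgroups of $\SO'(q,k)$, where $(k,q)$ is admissible. We remove the Schottky hypothesis, and determine exactly which geometrically finite subgroups have torsion-free lattice extensions. We also enlarge $\SO'(q,k)$ to the group $\PO(q,k)$ of all isometries that are projectively defined over $k$. See Section \ref{sec:background} for the terminology; $\CC$ denotes the convex core.

\begin{MainTheorem}
Let $(k,q)$ be admissible of signature $(d,1)$, $d\geq2$, and let $F\leq\PO(q,k)$ be torsion-free and geometrically finite. Then $F$ is contained in a lattice if and only if every parabolic element of $F$ has a positive power which is unipotent. In that case, for every $D>0$ and every compact $M_0\subseteq F\bs\Hd$, there is a torsion-free $D$-systolic lattice extension
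\[\Gamma\leq\langle F,\SO'(q,\mathcal{O}_k)\rangle\]
of $F$ such that the covering $F\bs\Hd\to\Gamma\bs\Hd$ is injective on $M_0\cup\CC(F\bs\Hd)$. If $q$ is anisotropic, the condition on parabolics is automatic and $\Gamma$ is cocompact.
\end{MainTheorem}

In particular, the theorem applies to every torsion-free convex cocompact subgroup of $\SO'(q,k)$. We do not assume that $F$ is free, splits, or is cubulated. The case $d=3$ includes all torsion-free geometrically finite subgroups of $\mathrm{PGL}_2$ of an imaginary quadratic field, with no deformation needed.

The proof in \cite{HZ} develops Agol's inbreeding construction \cite{Agol} (see also \cite{BT,BHW,DH}). It cuts an arithmetic manifold along the disjoint hyperplanes that define a classical Schottky group. A general $F$ comes with no such hyperplanes, so we work instead with manifolds with corners. We glue them one color at a time subject to linear gluing equations, a scheme taken from Agol's proof of the virtual Haken conjecture \cite{AgolVHC}. Two further ingredients are needed. The gluing equations are solved by inclusion--exclusion over a cover of the convex core. The facets are then made to match by inserting extra arithmetic pieces, which avoids any appeal to subgroup separability in $F$.

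\subsection{Density of groups with lattice extensions}
The following was proved in \cite{HZ} for classical Schottky groups, and for $d=3$ it follows from \cite{Brooks}.

\begin{corollary}\label{cor:free}
Let $d\geq2$. Among the faithful convex cocompact representations of a finitely generated free group in $\Isom^+(\Hd)$, those whose image lies in a torsion-free cocompact lattice are dense. Every convex cocompact free subgroup of $\Isom^+(\Hd)$ is a Chabauty limit of torsion-free cocompact lattices.
\end{corollary}

\subsection{Totally geodesic embeddings}
Kolpakov, Reid and Slavich \cite{KRS} showed that an arithmetic manifold with holonomy in $\mathrm{O}'(q,k)$ embeds as a totally geodesic hypersurface. Kolpakov, Riolo and Slavich \cite{KRiS} extended this to manifolds glued from such arithmetic pieces along totally geodesic boundaries, allowing different forms on different pieces. For a single form, we need neither arithmeticity nor a decomposition.

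\begin{corollary}\label{cor:embed}
Let $(k,q)$ be admissible, and let $M=F\bs\Hd$ be a finite volume manifold with $F\leq\mathrm{O}'(q,k)$. For every $D>0$, $M$ embeds totally geodesically in a finite volume hyperbolic $(d+1)$-manifold $W$ so that all closed geodesics of $W$ of length at most $D$ lie in $M$. One can take $W$ closed if $k\neq\Q$, and orientable if $M$ is.
\end{corollary}

Section \ref{sec:background} collects the results we use. The Main Theorem is proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:applications}.

\section{Background and notations}\label{sec:background}

\subsection{Arithmetic lattices of simplest type}\label{subsec:arith}
Let $k\subset\R$ be a totally real number field with ring of integers $\mathcal{O}_k$, and let $q(x)=(x,x)$ be a quadratic form on $k^{d+1}$. The pair $(k,q)$ is \textbf{admissible} if $q$ has signature $(d,1)$ and is positive definite under all other embeddings of $k$. We take $\Hd$ to be one sheet of $\{q=-1\}$, with ideal boundary $S_\infty$. A prime, as in $\mathrm{O}'$ or $\SO'$, indicates the subgroup preserving this sheet. Write $\Gamma(N)$ for the principal congruence subgroup of level $N\geq1$ in $\Gamma(1)=\SO'(q,\mathcal{O}_k)$. These groups are lattices \cite{BHC}.

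Let $\PO(q,k)$ be the group of isometries whose action on lines is induced by a matrix in $\mathrm{GL}(d+1,k)$. Such a matrix rescales $q$ by an element of $k$. Hence $\PO(q,k)$ normalizes $\SO'(q,k)$, its squares lie in $\mathrm{O}'(q,k)$, and each of its conjugates of $\Gamma(N)$ contains some $\Gamma(N')$.

A \textbf{cusp point} is an isotropic $k$-line, viewed in $S_\infty$. Cusp points can exist only if $k=\Q$. By the Jordan decomposition, every parabolic element of $\PO(q,k)$ fixes a cusp point. So if $q$ is anisotropic, there are no parabolics and all lattices in $\PO(q,k)$ are cocompact. For sufficiently divisible $N$, the group $\Gamma(N)$ is torsion-free, has no loxodromics with $\ell\leq D$, and has unipotent cusp stabilizers. Unipotents fixing $\infty$ in the upper half-space model are Euclidean translations.

For geometric finiteness we refer to \cite{Bowditch}. Geometrically finite groups are finitely generated.

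\subsection{Periodic arrangements}\label{subsec:arr}
A \textbf{$k$-hyperplane} is a hyperplane $v^\perp$ with $v\in k^{d+1}$, $q(v)>0$. Its stabilizer in $\Gamma(N)$ acts on it with finite covolume \cite{BHC}, provided, when $d=2$, that $v^\perp$ is anisotropic.

Let $\Delta\leq\SO'(q,k)$ be torsion-free and commensurable with $\Gamma(1)$. A \textbf{$\Delta$-periodic arrangement} is a finite union of $\Delta$-orbits of $k$-hyperplanes. It is locally finite. Its \textbf{chambers} are the closures of its complementary components, and its \textbf{faces} are the chambers and their faces. There is a $\Delta$-invariant family of disjoint horoballs at the cusp points, each meeting only those hyperplanes that pass through its center. A face that meets one of these horoballs is a vertical prism there, and so has the center as an ideal point. Thus there are finitely many orbits of faces, and the stabilizer of a face acts cocompactly on the part outside the horoballs. In particular this stabilizer is geometrically finite.

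The next lemma is a familiar congruence argument; compare \cite{Millson,BT}.

\begin{lemma}\label{lem:gram}
Fix $v,v'\in k^{d+1}$ of positive norm, $g,g'\in\PO(q,k)$, $r>0$, and a compact $\beta\subset\Hd$. For all large $N$, all $u\in g\Gamma(N)g^{-1}v$ and all $u'\in g'\Gamma(N)g'^{-1}v'$:
\begin{enumerate}
\item if $d(u^\perp,u'^\perp)\leq r$, then $(u,u')=(v,v')$;
\item if $u^\perp$ meets $\beta$, then $u=v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $(u,u')-(v,v')$ lies in $N\mathfrak{a}$ for a fixed fractional ideal $\mathfrak{a}$. It is bounded at the identity embedding by hypothesis, and at the other embeddings by Cauchy--Schwarz. So it vanishes for large $N$. For (2), argue in the same way with the coordinates of $u-v$.
\end{proof}

When $v=v'$, conclusion (1) says that $e=u'-u$ is isotropic and orthogonal to $u$. Then either $u=u'$, or the two hyperplanes are disjoint and parallel at the cusp point spanned by $e$, with the same coorientation.

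We fix one auxiliary arrangement. Take a Dirichlet polyhedron of a torsion-free $\Gamma(N)$, centered on a $k$-line. It is bounded by finitely many $k$-hyperplanes. Let $\mathcal{H}$ be the union of their $\Gamma(1)$-orbits, and let $N_0$ be a multiple of $N$ for which Lemma \ref{lem:gram}(1) holds with $r=4$, $g=g'=1$, and $v=v'$ any normal to $\mathcal{H}$. Then each $\Gamma(N_0)$-orbit in $\mathcal{H}$ consists of disjoint hyperplanes, and the chambers of $\mathcal{H}$ have trivial stabilizers in $\Gamma(N_0)$.

\subsection{Separability}
A subset of a group is \textbf{separable} if it is closed in the profinite topology.

\begin{theorem}[Bergeron--Haglund--Wise, Minasyan--Mineh]\label{thm:sep}
For $\Delta$ as above, every product $A_1\cdots A_r$ of geometrically finite subgroups of $\Delta$ is separable in $\Delta$.
\end{theorem}

The case $r=1$ is due to \cite{BHW}; see also \cite{BW,Wise} for non-uniform lattices. The general case follows from it by \cite{MM}, since $\Delta$ is hyperbolic relative to virtually abelian groups and its geometrically finite subgroups are exactly its relatively quasiconvex ones \cite{Hruska}.

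Let $L\leq\Delta$ be geometrically finite, with profinite completion $\wh L$. Consider $L$-sets $\mathcal{X}$ with finitely many orbits and geometrically finite stabilizers $L_x$. The completion $\wh{\mathcal{X}}$ is obtained by replacing each orbit $L/L_x$ with $\wh L/\ol{L_x}$. By Theorem \ref{thm:sep}, $\mathcal{X}$ embeds in $\wh{\mathcal{X}}$, and $\ol{L_x}$ is the profinite completion of $L_x$. If $\mathcal{R}\subseteq\mathcal{X}\times\mathcal{X}'$ is a finite union of $L$-orbits, its closure is $\wh L\mathcal{R}$. Part (1) below is due to Minasyan \cite{Minasyan}.

\begin{lemma}\label{lem:cycles}
\begin{enumerate}
\item If $A,B\leq L$ are geometrically finite, then $\ol A\cap\ol B=\ol{A\cap B}$.
\item Let $\mathcal{R}_s\subseteq\mathcal{X}_s\times\mathcal{X}_{s+1}$ be $L$-invariant, for $s\in\Z/r$. Every tuple $(x_s)\in\prod\wh{\mathcal{X}}_s$ with $(x_s,x_{s+1})\in\wh L\mathcal{R}_s$ for all $s$ is a limit of tuples $(x'_s)$ with $(x'_s,x'_{s+1})\in\mathcal{R}_s$ for all $s$.
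\end{enumerate}
\end{lemma}

\begin{proof}
Let $L'\lhd L$ have finite index. In both parts it suffices to approximate modulo $\ol{L'}$.

(1) Given $g\in\ol A\cap\ol B$, pick $a\in A$ and $b\in B$ congruent to $g$. Then $b^{-1}a$ is in the closure of $(B\cap L')(A\cap L')$, so it equals $b'a'$ with $b'\in B\cap L'$, $a'\in A\cap L'$. The element $bb'=aa'^{-1}$ of $A\cap B$ is congruent to $g$.

(2) Successively choose $y_1,\dots,y_{r+1}$ with $(y_s,y_{s+1})\in\mathcal{R}_s$ and $(x_s,x_{s+1})=g_s(y_s,y_{s+1})$, where $g_s\in\ol{L'}$. Then $y_{r+1}=hy_1$ for some $h\in L'$. Since $g_{s-1}^{-1}g_s$ fixes $y_s$ and $g_1^{-1}g_rh$ fixes $y_1$, the element $h$ is in the closure of $L'_{y_r}\cdots L'_{y_1}$. So $h=h_r\cdots h_1$ with $h_s\in L'_{y_s}$, and the path $y_1,\ y_2,\ h_2^{-1}y_3,\ h_2^{-1}h_3^{-1}y_4,\dots$ closes up.
\end{proof}

We also use the following standard facts about profinite trees \cite[Chs.~2, 4, 6]{Ribes}.
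\begin{itemize}
\item[(T1)] Suppose a residually finite group acts cocompactly and without inversions on a tree, and all finite index subgroups of the vertex and edge stabilizers are separable. Then the completion of the tree is a profinite tree, and closures of subtrees are profinite subtrees.
\item[(T2)] Let a profinite group $Y$ act on a profinite tree. Every nonempty invariant profinite subtree contains a minimal one. A minimal invariant subtree with more than one vertex is the only minimal one. In particular, if $Y$ fixes a vertex, it fixes one in every nonempty invariant profinite subtree.
\item[(T3)] Nonempty fixed sets are subtrees, and finite groups fix vertices. Hence if $Y$ has a finite orbit, it fixes a vertex.
\end{itemize}

\section{Proof of the Main Theorem}\label{sec:proof}

The maximal parabolic subgroups of a lattice are crystallographic, so the condition on parabolics is necessary. The last sentence of the theorem follows from Section \ref{subsec:arith}. From now on we assume the condition and construct $\Gamma$.

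\subsection*{Notations}
Put $G=\langle F,\Gamma(1)\rangle$. An isometry is \textbf{short} if it is loxodromic with $\ell\leq D$. Polyhedra are closed, convex and locally finite, with nonempty interior. Their faces of codimension one and two are \textbf{facets} and \textbf{ridges}.

Here is an outline. We enclose the convex core of $F\bs\Hd$ in a manifold with corners whose boundary cancels, formally, against boundaries of compact polyhedra and of cusp neighborhoods (Claim \ref{claim:relation}). A polyhedron with a negative coefficient is replaced by its complement in an arithmetic manifold, cut into convex pieces (Claim \ref{claim:start}). The facets of the resulting pieces are colored $1,\dots,n$. For $j=n,\dots,1$, we make the facets of color $j$ match in pairs (Claim \ref{claim:match}) and glue them (Claim \ref{claim:glue}).

\subsection{Enlarging the cusps}
The first step is a standard combination; compare \cite{BC,MP}.

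\begin{claim}\label{claim:fullrank}
We may assume that every cusp of $F$ has rank $d-1$.
\end{claim}

\begin{proof}
Place a parabolic fixed point of smaller rank at $\infty$ in the upper half-space, and let $A$ be its stabilizer in $F$. Then $A$ acts cocompactly on an affine subspace $E\subset\R^{d-1}$, and by hypothesis it is virtually a group of translations in $\SO'(q,\Q)$. So the direction of $E$ is rational, and the translations orthogonal to $E$ contain a lattice $T\leq\Gamma(1)$ normalized by $A$. The group $A'=T\rtimes A$ is discrete, torsion-free and of rank $d-1$.

Let $V$ be the set of points of $\Hd$ at Euclidean distance more than $r$ from $E$, and let $W_r$ be the set of points at horizontal distance at most $r$ from $E$. By geometric finiteness, for large $r$ the region $A\bs V$ embeds in $F\bs\Hd$ and misses $M_0$, and $W_r$ contains the convex hull of the limit set. Scale $T$ so that its nonzero vectors are longer than $3e^Dr$. Now replace $A\bs V$ by $A'\bs\bigcap_{t\in T}tV$. The result is a complete geometrically finite manifold with group $F'=F*_AA'\leq G$ and one fewer cusp of small rank.

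The complement of $A\bs(\Hd-W_{e^Dr})$ in $F\bs\Hd$ embeds in the new manifold. It contains $M_0$, the convex core, and the $D$-neighborhood of the part that was not replaced. The inserted part embeds in $A'\bs\Hd$, so it contains no closed geodesic. Thus every short element of $F'$ is conjugate into $F$, and it suffices to prove the theorem for $F'$. Repeat for the other cusps.
\end{proof}

Let $X$ be the closed convex hull of the $F$-orbit of a large ball, so that $F\bs X$ contains $M_0$ and the convex core. By Claim \ref{claim:fullrank}, $F\bs X$ is the union of a compact set and finitely many horoball quotients.

\subsection{A linear relation among polyhedra}
We consider the following data. First, a free $G$-set $I$ with finitely many orbits, numbered $1,\dots,n$; the number $\chi(i)$ of the orbit of $i$ is its \textbf{color}. Second, depending $G$-equivariantly on $i\in I$:
\begin{itemize}
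\item a closed half-space $B_i$ bounded by a $k$-hyperplane $P_i$, anisotropic if $d=2$;
\item a finite set $S(i)\subset I$, consisting of $i$ and elements of smaller color.
\end{itemize}
Call $J\subseteq I$ \textbf{coherent} if:
\begin{itemize}
\item[(C1)] $S(i)\subseteq J$ for all $i\in J$;
\item[(C2)] if $i,l\in J$, $\chi(l)\leq\chi(i)$ and $d(P_i,P_l)\leq D$, then $l\in S(i)$;
\item[(C3)] if at most $d+1$ distinct elements of $J$ have hyperplanes pairwise within distance $D$, then the Gram matrix of their normals is nonsingular.
\end{itemize}
Put $C(J)=\Hd-\bigcup_{i\in J}\mathrm{int}\,B_i$. Suppose this is a polyhedron and $\Lambda\leq G$ acts on $J$ with finitely many orbits. Let $\partial(J,\Lambda)$ be the formal sum, over the $\Lambda$-orbits of facets $\phi\subset P_i$ of $C(J)$, of the $G$-orbits of the pairs $(i,\phi)$.

\begin{claim}\label{claim:relation}
There are such data, with every $S(i)$ coherent, and a finite relation
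\[\sum_{t\geq0}m_t\,\partial(J_t,\Lambda_t)=0,\qquad m_t\in\Z,\]
with the following properties.
\begin{itemize}
\item[(A1)] Each $J_t$ is coherent, and $C_t=C(J_t)$ is a polyhedron with compact facets on which $\Lambda_t$ acts with finite covolume.
\item[(A2)] $\Lambda_0=F$, $X\subseteq\mathrm{int}\,C_0$, and $m_0>0$.
\item[(A3)] For $t>0$, either $\Lambda_t=1$ and $C_t$ is compact, or $\Lambda_t$ is a discrete unipotent group and $m_t>0$.
\end{itemize}
\end{claim}

The idea is modeled on the additivity of the normal bundles of convex bodies \cite[Ch.~4]{Schneider}. We approximate convex sets by polyhedra using a rule so local that inclusion--exclusion survives.

\begin{proof}
\emph{Step 1: patches.} Let $\xi_1,\dots,\xi_b$ represent the cusps of $F$; in the convex cocompact case $b=0$. Choose a torsion-free $\Gamma(N)$ with unipotent cusp stabilizers, such that its stabilizer of each $\xi_s$ is contained in $\stab_F(\xi_s)$, say with index $n_s$. Put $(X_0,F_0)=(X,F)$, and $(X_s,F_s)=(\Hd,\Gamma(N))$ for $1\leq s\leq b$.

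In each $X_s$ choose an $F_s$-invariant family of disjoint closed horoballs, one at each parabolic fixed point, using the same horoball $O_s$ at $\xi_s$ in $X_0$ and in $X_s$. Add finitely many orbits of closed balls, each disjoint from its other translates, to obtain a cover $\mathcal{U}_s$ of $X_s$ with a Lebesgue number. So there are $\lambda>0$ and equivariant maps $u:X_s\to\mathcal{U}_s$ such that $u(x)$ contains the $\lambda$-ball about $x$ in $X_s$.

A \textbf{patch} is a nonempty set $U_\alpha=X_s\cap\bigcap\alpha$, indexed by a finite subset $\alpha\subset\mathcal{U}_s$ and equipped with the group $\stab_{F_s}(\alpha)$. There are finitely many orbits of patches. Apart from $U_\varnothing=X_s$ and the horoballs, all patches are compact with trivial group. Every patch is convex and has cocompact boundary.

Form a space $Z$ from $\bigsqcup_s G\times_{F_s}X_s$ by identifying $[g,x]$ in the $s$-th summand with $[g,x]$ in the $0$-th whenever $x\in O_s$. Then $Z$ is a principal $G$-cover of the locally compact $d$-dimensional space obtained by attaching $b$ copies of $\Gamma(N)\bs\Hd$ to the cusps of $F\bs X$ along finite coverings. Give $Z$ its path metric, with infinite distance between components. The map $\pi[g,x]=gx$ to $\Hd$ is $1$-Lipschitz, so $x\mapsto[1,x]$ embeds each $X_s$ isometrically. In this way we also regard patches as subsets of $Z$. Let $Z_0$ be the union of the $G$-translates of their boundaries. Then $G\bs Z_0$ is compact.

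Put $\varepsilon=\lambda/(4d+4)$. A compact metric space of dimension at most $d$ is covered by $d+1$ finite families of disjoint closed sets of arbitrarily small diameter \cite{Ostrand}. So there are $G$-invariant sets $Z^0,\dots,Z^d$ covering $Z_0$, and $0<\eta<\varepsilon$, such that every sequence in one $Z^\kappa$ with steps less than $\eta$ has diameter less than $\varepsilon$. We also take $\eta<d(z,gz)$ for all $z\in Z_0$ and $g\neq1$. Put $\delta=\eta/3$.

\emph{Step 2: half-spaces.} For a closed convex $U\subseteq\Hd$, let $\Omega_U$ be the set of points of $S_\infty$ that are not ideal points of $U$. Let $p_U:\Hd\cup\Omega_U\to U$ be the nearest point projection, defined at infinity by Busemann functions. There is $R$, independent of $U$, with this property:
\begin{itemize}
\item[$(*)$] if $\zeta\in\Omega_U$ is an ideal point of a half-space $B$ and $d(B,p_U(\zeta))\geq R$, then the closed $D$-neighborhood of $B$ misses $U$, has its ideal points in $\Omega_U$, and is mapped with them into the open $\delta/2$-ball about $p_U(\zeta)$.
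\end{itemize}
Indeed, seen from $x=p_U(\zeta)$, a point $y$ of this neighborhood makes an angle at most $\omega$ with $\zeta$, where $\omega\to0$ as $R\to\infty$. Points of $U$ make an angle at least $\pi/2$ with $\zeta$. So the triangle $x,p_U(y),y$ has angles at least $\pi/2-\omega$ and $\pi/2$ at its first two vertices, which gives $\tanh d(x,p_U(y))\leq\sin\omega$.

Since $G$ acts cocompactly on $Z_0\times S_\infty$, we can choose finitely many triples $(z_a,\zeta_a,B_a)$ as follows. Here $z_a\in Z_0$, $B_a$ is a half-space with $d(B_a,\pi(z_a))>R+\delta$, and $\zeta_a$ lies in the open ball $B_a^\infty\subset S_\infty$ determined by $B_a$. We require that the $G$-translates of the sets $\{z:d(z,z_a)<\delta/2\}\times B_a^\infty$ cover $Z_0\times S_\infty$. Number the triples so that $z_a\in Z^{\kappa(a)}$ with $\kappa$ nondecreasing.

For an index $i=(g,a)$ with $g\in G$, put $(z_i,\zeta_i,B_i)=g(z_a,\zeta_a,B_a)$, and call $a$ its \textbf{height}. Distinct indices $i,l$ are \textbf{adjacent} if $d(z_i,z_l)<\eta$. Adjacent indices have different heights, and there are finitely many $G$-orbits of sets of pairwise adjacent indices. For such a set of size at most $d+1$, the Gram determinant is therefore a nonzero polynomial in the normals of the $B_a$. Our requirements survive small perturbations of the $B_a$. So we may assume that these determinants are nonzero and that each $P_a=\partial B_a$ is a $k$-hyperplane. For $d=2$ we may also assume it is anisotropic, since such hyperplanes exist and $\SO'(q,k)$ is dense in $\SO'(q,\R)$.

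For a patch $U$ define
\[J_U=\{i\;:\;\zeta_i\in\Omega_U\text{ and }d(p_U(\zeta_i),z_i)<\delta\text{ in }Z\}.\]
The group of $U$ acts on $J_U$ with finitely many orbits. By $(*)$, the half-spaces $B_i$, $i\in J_U$, miss $U$ and form a locally finite family. Also by $(*)$, if two of them are within distance $D$, then $d(z_i,z_l)<3\delta$, so their indices are adjacent.

Given $\zeta\in\Omega_U$, there is an $i$ with $\zeta\in B_i^\infty$ and $d(p_U(\zeta),z_i)<\delta/2$, and $(*)$ shows that $i\in J_U$. Thus the $B_i^\infty$, $i\in J_U$, cover $\Omega_U$. Since $p_U$ is proper, $C(J_U)$ has compact facets and $C(J_U)-\mathrm{int}\,U$ is cocompact.

For $i\in J_U$, let $S_U(i)$ consist of $i$ and all indices reached from $i$ by chains of adjacent elements of $J_U$ with decreasing heights. Along such a chain $\kappa$ changes at most $d$ times. Hence
\begin{equation}\label{eq:range}
d(z_i,z_l)<(d+1)(\varepsilon+\eta)<\lambda/2\qquad\text{for all }l\in S_U(i).
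\end{equation}

\emph{Step 3: inclusion--exclusion.} Let $\partial U$ now denote the formal sum, over the orbits of facets $\phi\subset P_i$ of $C(J_U)$, of the $G$-orbits of the triples $(i,S_U(i),\phi)$. We show that for each $s$,
\begin{equation}\label{eq:incl}
\sum_{\alpha\bmod F_s}(-1)^{|\alpha|}\,\partial U_\alpha=0.
\end{equation}
Given a pair $(\alpha,i)$ with $i\in J_{U_\alpha}$, put $x=p_{U_\alpha}(\zeta_i)$. Let $\alpha'$ be the symmetric difference of $\alpha$ and $\{u(x)\}$. The convex sets $U_\alpha$ and $U_{\alpha'}$ agree in the open $\lambda$-ball about $x$. A local minimum of a Busemann function on a convex set is the global minimum, so the two projections agree wherever either takes a value in this ball.

It follows that $(\alpha,i)\mapsto(\alpha',i)$ is an $F_s$-equivariant involution, and that $J_{U_\alpha}$ and $J_{U_{\alpha'}}$ contain the same indices $l$ with $d(z_i,z_l)<\lambda/2$. By \eqref{eq:range}, the involution preserves $S_U(i)$. It also preserves $P_i\cap C(J_U)$, which depends only on the elements of $J_U$ adjacent to $i$. As it reverses the sign $(-1)^{|\alpha|}$, we obtain \eqref{eq:incl}.

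From the relation for $s=0$, subtract $1/n_s$ times the relation for each $s\geq1$. The patches $X_s=\Hd$ contribute nothing, and the contributions of the $O_s$ cancel. The patch $X$ has coefficient $1$, and the remaining horoballs have positive coefficients $1/n_s$. Clear denominators.

\emph{Step 4: colors.} Let $I$ be the union of the $G$-orbits of the pairs $(i,S_U(i))$, each carrying the half-space $B_i$. Number these finitely many orbits so that smaller height implies smaller color. For $l\in S_U(i)$, the set $S_U(l)$ is a subset of $S_U(i)$ determined by $l$ and $S_U(i)$. So we can define
\[S\big((i,S_U(i))\big)=\{(l,S_U(l)):l\in S_U(i)\}.\]
Regard $J_U$ as a subset of $I$ through $i\mapsto(i,S_U(i))$. By Step 2 it is coherent, and so is each of its subsets satisfying (C1). The relation of Step 3 has the required form.
\end{proof}

\subsection{Walls and blocks}\label{subsec:blocks}
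We first fix a homomorphism $\theta$ from $G$ onto a finite group $Q$ such that $\ker\theta$ contains some $\Gamma(N)$, and no short element of $F$ maps into a Sylow subgroup of $Q$. To find it, let $G$ act on $(d+1)\times(d+1)$ matrices by conjugation. This faithful representation has entries in $\mathcal{O}_k[1/h]$ for some integer $h$. If $p\nmid h$ is prime, an element of infinite order has order divisible by $p$ modulo all large powers of $p$. There are finitely many conjugacy classes of short elements in $F$, so we can reduce modulo a large power of the product of two such primes.

Choose $i_a\in I$ of each color $a$, and levels $N_1\mid N_1'\mid N_2\mid N_2'\mid\cdots\mid N_n'$. For $i=gi_a$ put
\[\Gamma_i=g\Gamma(N_a)g^{-1},\qquad K_i=\stab_{\Gamma_i}(B_i),\qquad\Delta_i=g\Gamma(N'_a)g^{-1}K_i.\]
A \textbf{wall} is a subset $w=K_ii$ of $I$. The color, the half-space, the hyperplane and these three groups depend only on $w$, and we index them by $w$. The group $G$ permutes the walls, and $\stab_G(w)=K_w$. When we speak of a wall geometrically, we mean $P_w$. The \textbf{family} of $w$ is the orbit $[w]=\Delta_ww$.

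For finite $J\subset I$, let $\A(J)$ be the union of the families of the walls $K_ii$, $i\in J$. Let $\mathcal{J}$ be the finite list consisting of the sets $S(i_a)$ and those $J_t$ for which $C_t$ is compact.

\begin{claim}\label{claim:levels}
The levels can be chosen so that the following hold.
\begin{itemize}
\item[(W1)] $\Gamma(N_1)$ lies in $\Gamma(N_0)\cap\ker\theta$, has no short elements, and has unipotent cusp stabilizers.
\item[(W2)] For $w=K_ii$, the set $\A_w:=\A(S(i))$ depends only on $[w]$. The set $\A_w^-:=\A_w-[w]$ is $\Gamma_w$-invariant and consists of walls of smaller color.
\item[(W3)] Let $J$ be a $G$-translate of a member of $\mathcal{J}$. If $w\in\A(J)$, then $\A_w\subseteq\A(J)$, and $\A_w$ contains every $w'\in\A(J)$ with $\chi(w')\leq\chi(w)$ and $d(P_w,P_{w'})\leq D$.
\item[(W4)] For such $J$, the walls of $\A(J)$ through a point of $\Hd$ have distinct colors and independent normals. At a cusp point, the walls of one family are parallel, and the Euclidean normal directions of the different families present are independent.
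\item[(W5)] For $i\in J_t$, a wall of $\A(S(i))$ that meets $P_i\cap C_t$ is of the form $K_ll$ with $l\in S(i)$. If $C_t$ is compact, it is a chamber of $\A(J_t)$.
\item[(W6)] If distinct walls $w$ and $w'\in[w]$ pass through a cusp point $\xi$, there is a unipotent $\tau\in\Gamma_w$ fixing $\xi$, with $\tau w=w'$, which preserves the half-space of every wall of $\A_w^-$ through $\xi$.
\end{itemize}
\end{claim}

\begin{proof}
Choose $N_1$ so that (W1) holds, and so that Lemma \ref{lem:gram}(1) applies, with $r=D$, to any two indices in one member of $\mathcal{J}$. By Lemma \ref{lem:gram}(2) we can also ensure (W5), as there are finitely many compact sets to consider. Given the earlier levels, choose $N_a$ so that $\Gamma(N_a)\leq\Delta_l$ for all $l\in S(i_a)-\{i_a\}$. This gives (W2).

Fix $k$-normals $v_i$ for $i\in J$, and give the wall $\gamma K_ii$, $\gamma\in\Delta_i$, the normal $\gamma v_i$. Walls of $\A(J)$ that are pairwise within distance $D$ then have the same Gram matrix as the corresponding $v_i$. So (W3) follows from (C1) and (C2). Likewise (W4) follows from (C2), (C3) and the remark after Lemma \ref{lem:gram}.

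It remains to choose $N'_a$, given $N_a$, so that (W6) holds. Here $k=\Q$, and we may assume $w=K_{i_a}i_a$, with integral normal $v$. The normal of $w'$ is $v+e$, where $e\in N_a'\Z^{d+1}$ spans $\xi$. From each family in $\A_w^-$ that has a wall through $\xi$, take the normal $u_s$ of one such wall; the others differ from $u_s$ by multiples of $e$. The Gram matrix of $v$ and the $u_s$ is nonsingular and belongs to a fixed finite list. So their span contains a vector $u$ with $(u,v)=1$ and all $(u,u_s)=0$, whose denominators are bounded independently of the levels. The unipotent isometry
\[\tau(x)=x+(x,u)e-(x,e)u-\tfrac12q(u)(x,e)e\]
fixes $e$ and the $u_s$, and sends $v$ to $v+e$. It lies in $\Gamma(N_a)$ if $N'_a$ is sufficiently divisible. Then $\tau w$ and $w'$ are $\Gamma_w$-translates of $w$ with the same half-space, so they are equal.
\end{proof}

\begin{definition*}
A \textbf{block} $(C,\Lambda)$ consists of a polyhedron $C$, a label on each facet by a wall containing it, and a discrete torsion-free $\Lambda\leq G$ preserving $C$ and the labeling. We require finitely many orbits of facets, finite volume for $\Lambda\bs C$ and for its boundary, and the following.
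\begin{itemize}
\item[(B1)] If facets labeled $w,w'$ contain points at distance at most $D$, and $\chi(w')\leq\chi(w)$, then $w'\in\A_w$.
\item[(B2)] The relative interior of a facet labeled $w$ meets no wall of $\A_w^-$.
\item[(B3)] A cusp point that is an ideal point of a facet is also an ideal point of a second facet of the same color.
\end{itemize}
\end{definition*}

There are two basic examples. Each $(C_t,\Lambda_t)$ is a block, by (A1), (C2) and (W5). Next, let $J\in\mathcal{J}$ and let $\Delta$ have finite index in $\bigcap_{i\in J}\Delta_i$. A chamber of $\A(J)$, with any finite index subgroup of its stabilizer in $\Delta$, is a block without short elements. Here (B1) and (B2) follow from (W3). For (B3), note that by (W4) the cross-section of a chamber at a cusp point is affinely a product of intervals and a Euclidean space.

A \textbf{cell} is a wall $w$ together with the closure $c$ of a component of $P_w$ minus the walls of $\A_w^-$. Its stabilizer $K_c\leq K_w$ in $G$ acts on $c$ with finite covolume. By (B2), every facet of a block lies in a unique cell of its label $w$. The facet is \textbf{positive} if $C\subseteq B_w$, and \textbf{negative} otherwise. Its \textbf{type} is the $G$-orbit of $(\phi,w,\stab_\Lambda(\phi))$. We always count facets modulo $\Lambda$.

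A finite collection of blocks, with repetitions allowed, is \textbf{balanced} if, for each $G$-orbit of cells, the positive and the negative facets lying in those cells have the same total covolume. For example, representatives of the $\Delta$-orbits of chambers of $\A(J)$, with their full stabilizers, form a balanced collection, since every facet is seen once from each side. We call this collection the \textbf{dissection} of $\Delta\bs\Hd$.

A collection is \textbf{good} if it has a distinguished block $(C,\Lambda)$ such that:
\begin{itemize}
\item $X\subseteq\mathrm{int}\,C$, $F\leq\Lambda$, and $F\bs X\to\Lambda\bs C$ is injective;
\item every short element of $\Lambda$ is conjugate in $\Lambda$ into $F$;
\item no other block has short elements.
\end{itemize}
We will need to take multiples of a collection without duplicating the short geodesics.

\begin{claim}\label{claim:multiply}
Given a good collection and $m\geq1$, there are a positive multiple $m'$ of $m$ and a good collection having exactly $m'$ times as many facets of each type and sign.
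\end{claim}

\begin{proof}
For a Sylow subgroup $Q_p\leq Q$, take the cover of each block determined by the action of its group on $Q/Q_p$. These covers are unions of blocks without short elements, by the choice of $\theta$. Facet stabilizers lie in conjugates of $\Gamma(N_1)$, hence in $\ker\theta$. So every facet lifts to $[Q:Q_p]$ facets of the same type. The indices $[Q:Q_p]$ have greatest common divisor $1$, so some nonnegative integer combination of them is $-1$ modulo $m$. Add the corresponding covers to the original collection.
\end{proof}

\begin{claim}\label{claim:start}
There is a good balanced collection.
\end{claim}

\begin{proof}
Apply Claim \ref{claim:multiply} to the single block $(C_0,F)$ with $m=m_0$, and scale the relation of Claim \ref{claim:relation} so that $m_0=m'$. For $t>0$ with $m_t>0$, add $m_t$ copies of $(C_t,\Lambda_t)$. If $m_t<0$, then $C_t$ is compact, and by (W5) it is a block of a dissection along $\A(J_t)$. Add $|m_t|$ copies of that dissection with $C_t$ removed. The relation says that the result is balanced.
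\end{proof}

\subsection{Matching the facets}
Let $\mathcal{B}$ be a good balanced collection whose facets have colors at most $j$. Call the facets of color $j$ \textbf{top} facets. Let $\phi$ be a top facet of $(C,\Lambda)$, labeled $w$. By (B1) and (W4), all other facets meeting $\phi$ have labels in $\A_w^-$. So the top facets of $C$ are disjoint, and by (B2) each is an entire cell. By (W4), each wall of $\A_w^-$ through a point of $\phi$ contains a ridge of $\phi$ through that point. Therefore:
\begin{itemize}
\item[$(**)$] near each point $x\in\phi$, the block $C$ is bounded by exactly the walls of $\A_w$ through $x$, and these are the labels of its facets there.
\end{itemize}

Fix a cell $c$ of color $j$. Move each positive facet equivalent to $c$ onto $c$ by an element of $G$. Its stabilizer becomes a finite index subgroup of $K_c$. Let $\Sigma_c^+$ be the disjoint union of the resulting coset spaces, and define $\Sigma_c^-$ likewise. These are finite $K_c$-sets, and $|\Sigma_c^+|=|\Sigma_c^-|$ because $\mathcal{B}$ is balanced. We say that $\mathcal{B}$ is \textbf{matched} if $\Sigma_c^+\cong\Sigma_c^-$ for all $c$. Equivalently, each type of top facet occurs equally often with both signs. The next claim says that this already holds in the cusps.

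\begin{claim}\label{claim:cusps}
If a cusp point $\xi$ is an ideal point of $c$, then $\Sigma_c^+\cong\Sigma_c^-$ as $\stab_{K_c}(\xi)$-sets.
\end{claim}

\begin{proof}
Let $\phi$ be a top facet of a block $(C,\Lambda)$, with label $w$ and an ideal cusp point $\xi$. By (B3) there is a second top facet $\phi'$ at $\xi$, and by (B1) its label $w'$ lies in $[w]$. The two walls are parallel with the same coorientation. So $\phi'$ is unique, and its sign is opposite to that of $\phi$.

Take $\tau$ from (W6). The walls of $\A_w^-$ that bound $\phi$ at $\xi$ also bound $C$, and $\tau$ preserves their half-spaces. So $\phi'\subseteq\tau\phi$ inside a small horoball at $\xi$. Both are cells of $w'$, hence $\phi'=\tau\phi$. The groups $\stab_\Lambda(\phi,\xi)$ and $\stab_\Lambda(\phi',\xi)$ are equal. They consist of translations by (W1), and so commute with $\tau$.

Thus $(\phi,\xi)\mapsto(\phi',\xi)$ is a $\Lambda$-equivariant involution which reverses signs and preserves the $G$-orbit of $(\phi,w,\xi,\stab_\Lambda(\phi,\xi))$. The orbits of $\stab_{K_c}(\xi)$ on $\Sigma_c^\pm$ correspond to the pairs of sign $\pm$ that are $G$-equivalent to $(c,\xi)$, and have these groups as stabilizers. The claim follows.
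\end{proof}

To see that the cusps are the only obstruction, we need a profinite malnormality statement. Results of this kind were proved by Wilton and Zalesskii \cite{WZ} for virtually compact special groups. We give a direct argument, which also covers non-uniform lattices.

\begin{claim}\label{claim:malnormal}
Let $\Delta\leq\Gamma(N_0)$ have finite index. Let $C$ be a chamber of a $\Delta$-periodic arrangement, $L=\stab_\Delta(C)$, and $\mathcal{F}$ an $L$-invariant set of pairwise disjoint facets of $C$. Suppose a nontrivial closed subgroup $Y\leq\wh L$ fixes $A\in\mathcal{F}$ and another point $B\in\wh{\mathcal{F}}$. Then $Y$ is conjugate in $\ol{L_A}$ into $\ol{L_A\cap L_\xi}$, for some cusp point $\xi$ that is an ideal point of $A$.
\end{claim}

\begin{proof}
Let $\mathcal{H}_1,\dots,\mathcal{H}_r$ be the $\Delta$-orbits in the arrangement $\mathcal{H}$ of Section \ref{subsec:arr}. The hyperplanes of $\mathcal{H}_s$ that meet $\mathrm{int}\,C$ cut $C$ into regions, with a dual $L$-tree $\mathcal{T}_s$. All convex sets below are faces of periodic arrangements, so Theorem \ref{thm:sep} and Lemma \ref{lem:cycles} apply to their stabilizers. By (T1), each $\wh{\mathcal{T}}_s$ is a profinite tree.

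We first show that $Y$ fixes no vertex in some $\wh{\mathcal{T}}_s$. Suppose otherwise. Assume inductively that a conjugate of $Y$ lies in $\ol{L_E}$, where $E$ is a region of $C$ cut along $\mathcal{H}_1,\dots,\mathcal{H}_{s-1}$. The regions meeting $\mathrm{int}\,E$ span a subtree of $\mathcal{T}_s$ on which $L_E$ acts cocompactly. By (T2), the conjugate fixes a vertex in the closure of this subtree. That vertex is an $\ol{L_E}$-translate of a region $E'$, so by Lemma \ref{lem:cycles}(1) a conjugate of $Y$ lies in $\ol{L_{E\cap E'}}$. After $r$ steps this group is trivial, a contradiction.

Fix such an $s$. The regions meeting a given facet span a subtree of $\mathcal{T}_s$. Taking closures and translating, we get $Y$-invariant subtrees associated with $A$ and with $B$. By (T2) they share an edge $H$, and by (T3) the orbit $YH$ is infinite. So for any $N$ there is $H'\in YH-\{H\}$ in the same $\ol{L\cap\Gamma(N)}$-orbit as $H$. There are finitely many $L$-orbits of pairs consisting of a facet and an edge hyperplane meeting it. By Lemma \ref{lem:cycles}(2), $(A,H,B,H')$ is therefore a limit of quadruples $(A_\nu,H_\nu,B_\nu,H'_\nu)$ of actual facets and hyperplanes in which cyclically consecutive terms meet. Eventually $A_\nu\neq B_\nu$, and $H_\nu,H_\nu'$ are distinct and in one $\Gamma(N)$-orbit.

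We claim that, if $N$ was chosen large, then $d(A_\nu,B_\nu)\leq4$. In a geodesic quadrilateral in $\Hd$, some pair of opposite sides is within distance $4$. So we may assume $d(H_\nu,H'_\nu)\leq4$. Then these hyperplanes have integral normals $u$ and $u+e$, with $q(u)$ fixed and $e\in N\Z^{d+1}$ isotropic. In the upper half-space model with height $1/|(x,e)|$, they are parallel vertical hyperplanes at Euclidean distance $q(u)^{-1/2}$. A geodesic segment joining them reaches at least half that height. So it contains a point with $|(x,e_0)|\leq2q(u)^{1/2}/N$, where $e_0$ is primitive on the line of $e$. For large $N$ it follows that $A_\nu$ and $B_\nu$ both enter the horoball of Section \ref{subsec:arr} at $e_0$. They then share this ideal point and are at distance $0$.

There are finitely many $L$-orbits of pairs in $\mathcal{F}$ that are within distance $4$ and share no cusp point. If such a pair is distinct, its stabilizer is trivial: a loxodromic in it would have its axis in both facets, and a parabolic would give a common cusp point. By Lemma \ref{lem:cycles}(1), $(A,B)$ is not a limit of these pairs, since $Y\neq1$. So $A_\nu$ and $B_\nu$ eventually share a cusp point.

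Let $\mathcal{R}$ be the set of pairs consisting of a member of $\mathcal{F}$ and one of its ideal cusp points. It is a finite union of $L$-orbits. By compactness there is $\xi$, in the completion of the set of cusp points of $C$, with $(A,\xi),(B,\xi)\in\wh L\mathcal{R}$. This $\xi$ is unique. Otherwise Lemma \ref{lem:cycles}(2) would give two disjoint facets with two common ideal points, which is impossible by convexity. Hence $Y$ fixes $(A,\xi)$. This pair is an $\ol{L_A}$-translate of a pair in $\mathcal{R}$, and Lemma \ref{lem:cycles}(1) finishes the proof.
\end{proof}

\begin{claim}\label{claim:match}
There is a good, balanced and matched collection whose facets have colors at most $j$.
\end{claim}

\begin{proof}
Fix a cell $c$ of the wall $w=K_{i_j}i_j$. Consider the \textbf{defect} $\sigma_c=\Sigma_c^+-\Sigma_c^-$ of $\mathcal{B}$, a formal difference of finite $K_c$-sets. We construct a balanced collection, with colors at most $j$ and no short elements, whose defect is $-m\sigma_c$ at $c$ for some $m\geq1$, and zero at all other orbits of cells of color $j$.

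Let $C$ be the chamber of $\A_w$ having $c$ as a positive facet. Put $L=\stab_{\Delta_w}(C)$, so that $L_c=K_c$, and let $\mathcal{F}$ be the set of top facets of $C$. Let $Y\leq\wh L$ be a closed subgroup fixing $A\in\wh{\mathcal{F}}$. If $A=gc$ with $g\in\wh L$, define
\[f(A,Y)=\big|(\Sigma_c^+)^{g^{-1}Yg}\big|-\big|(\Sigma_c^-)^{g^{-1}Yg}\big|,\]
where the exponents denote fixed sets. If $A\notin\wh Lc$, put $f(A,Y)=0$. Balance gives $f(A,1)=0$. So by Claims \ref{claim:cusps} and \ref{claim:malnormal}, $f(A,Y)=0$ whenever $Y$ fixes a second point of $\wh{\mathcal{F}}$. Therefore $f(A,Y)$ depends only on the conjugacy class of $Y$.

The pairs $(A,Y)$ form a compact space on which $f$ is locally constant. By compactness, there is a finite quotient of $\wh L$ such that $f(A,Y)$ depends only on the conjugacy class of the image of $Y$. We now use Burnside's theorem on marks \cite[\S1.2]{tD}. It says that a finite set with an action of a finite group is determined by the numbers of fixed points of subgroups, and that every integer-valued function on conjugacy classes of subgroups has a positive multiple realized by a difference of two such sets. So there are $m\geq1$ and finite $L$-sets $T^\pm$ such that $T^+-T^-$ restricts to $m\sigma_c$ on $K_c$, and to zero on $L_A$ for all $A\in\mathcal{F}-Lc$. In particular $|T^+|=|T^-|$.

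The covers of $L\bs C$ given by $T^+$ and $T^-$ are unions of blocks. By Theorem \ref{thm:sep}, each finite index subgroup of $L$ is the intersection of $L$ with a finite index subgroup of $\Delta_w$. So the blocks of the first cover all occur in the dissection of a finite, possibly disconnected, cover of $\Delta_w\bs\Hd$. This dissection is balanced and has zero defects. Replace those blocks by the blocks of the second cover. The degrees agree, so the collection remains balanced, and its defects are as required.

Do this for each of the finitely many orbits of cells with $\sigma_c\neq0$, obtaining integers $m_c$. Use Claim \ref{claim:multiply} to multiply $\mathcal{B}$ by a common multiple $m'$ of the $m_c$. Then add $m'/m_c$ copies of the collection constructed for $c$.
\end{proof}

\subsection{Gluing}

\begin{claim}\label{claim:glue}
If there is a good, balanced and matched collection with colors at most $j$, then there is a good balanced collection with colors at most $j-1$.
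\end{claim}

\begin{proof}
Pair each positive top facet with a negative one of the same type, and glue the quotients $\Lambda\bs C$ using the corresponding elements of $G$. Take a component of the result, with fundamental group $\Lambda'$ and universal cover $C'$. Then $C'$ is a tree of old blocks, and it has a developing map with holonomy in $G$. By $(**)$, the other facets continue straight across each glued facet, keeping their labels. So $C'$ is locally isometric to convex subsets of $\Hd$, and shortest paths in $C'$ develop to geodesics. We may therefore identify $C'$ with a convex subset of $\Hd$, and $\Lambda'$ with a discrete torsion-free subgroup of $G$.

A segment joining two old blocks meets every glued facet on the tree path between them. Applying (B1) in the intermediate blocks gives:
\begin{itemize}
\item[$(\dagger)$] if the segment has length at most $D$, the labels of these glued facets lie in one family.
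\end{itemize}
By $(**)$, each glued facet is the whole intersection of $C'$ with its hyperplane. Families are locally finite, so by $(\dagger)$ a ball of diameter $D$ meets only finitely many old blocks. Hence $C'$ is a polyhedron. Its facets are unions of old facets with a common label of color less than $j$. The finiteness requirements for a block are inherited, and so is balance.

To check (B1), take points at distance at most $D$ in facets labeled $w$ and $w'$, with $\chi(w')\leq\chi(w)$. We may assume they lie in different old blocks. Let $[w_0]$ be the family given by $(\dagger)$. By (B1) in the first and last blocks, and (W2), both $w$ and $w'$ lie in $\A_{w_0}$. Then $w'\in\A_w$ by (W3).

Suppose (B2) fails, so that some $w'\in\A_w^-$ meets the relative interior of a new facet labeled $w$. Since $w'$ misses the relative interiors of the old facets, $P_w\cap P_{w'}$ lies in the wall $w_0$ of a glued facet that meets the new facet. Then $w_0,w,w'\in\A_{w_0}$ have a common point and dependent normals, contrary to (W4).

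For (B3), let $\xi$ be an ideal cusp point of a new facet $\phi$ labeled $w$. The glued facets contain finitely many $\Lambda'$-orbits of ridges. So those meeting $\phi$ form finitely many orbits under $\stab_{\Lambda'}(\phi)\leq\Gamma_w$, and their hyperplanes belong to a $\Gamma_w$-periodic arrangement. A ray in $\phi$ toward $\xi$ eventually crosses none of them, so it ends in a single old facet. Now apply (B3) in the old block.

Finally, let $\gamma\in\Lambda'$ be short. Suppose it fixes no vertex of the tree of blocks. Then its axis, which lies in $C'$, meets a glued facet, say with label $w$. By $(\dagger)$ we have $\gamma w\in[w]$, so $\gamma\in\Delta_w$, contrary to (W1). Thus $\gamma$ is conjugate into the group of an old block. The new collection is therefore good, with the component containing the old distinguished block as its distinguished block.
\end{proof}

Start from Claim \ref{claim:start}, and apply Claims \ref{claim:match} and \ref{claim:glue} for $j=n,\dots,1$. We obtain a good collection with no facets. Its distinguished block is $(\Hd,\Gamma)$, where $\Gamma\leq G$ is a torsion-free lattice. By goodness, $\Gamma$ is a $D$-systolic extension of $F$, and $F\bs X$ embeds in $\Gamma\bs\Hd$. This proves the Main Theorem.\qed

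\section{Applications}\label{sec:applications}

\subsection{Approximation by cocompact lattices}

\begin{proof}[Proof of Corollary \ref{cor:free}]
Fix an admissible $(k,q)$ with $q$ anisotropic, and let $\rho$ be a faithful convex cocompact representation of a free group. Perturb the images of a free basis into the dense subgroup $\SO'(q,k)$, obtaining $\rho_\nu\to\rho$. By the stability of convex cocompactness, the orbit maps of the $\rho_\nu$ are eventually quasi-isometric embeddings with uniform constants. So the $\rho_\nu$ are faithful and convex cocompact, and their images $F_\nu$ converge to the image of $\rho$ in the Chabauty topology.

Fix $o\in\Hd$. Apply the Main Theorem to $F_\nu$, with $M_0$ the image of the ball of radius $\nu$ about $o$. This gives torsion-free cocompact lattices $\Gamma_\nu\geq F_\nu$, which proves density. Every element of $\Gamma_\nu$ that moves $o$ by at most $\nu$ lies in $F_\nu$. So $\Gamma_\nu$ and $F_\nu$ have the same Chabauty limit.
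\end{proof}

\subsection{Embedding hypersurfaces}

\begin{proof}[Proof of Corollary \ref{cor:embed}]
The form $q\oplus\langle1\rangle$ is admissible, and it is anisotropic if $k\neq\Q$. Let $F$ act trivially on the new coordinate. It is then a geometrically finite group of isometries of $\mathbb{H}^{d+1}$ with convex core $M$. Its parabolics have unipotent powers, because it is a lattice in $\Isom(\Hd)$. Let $\Gamma$ be given by the Main Theorem, and put $W=\Gamma\bs\mathbb{H}^{d+1}$. Then $M$ embeds in $W$ and contains all closed geodesics of length at most $D$. If $F$ preserves orientation, so does $\Gamma\leq\langle F,\SO'(q\oplus\langle1\rangle,\mathcal{O}_k)\rangle$.
\end{proof}

For a group with torsion, the Main Theorem and Selberg's lemma give an extension only of a finite index subgroup. We have not settled the following.

\begin{question}
Let $F\leq\PO(q,k)$ be a geometrically finite group with torsion whose parabolic elements have unipotent powers. Is $F$ itself contained in a lattice?
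\end{question}

\end{document}
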